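\documentclass{amsart}

\usepackage{amssymb, amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Conj}[Thm]{Conjecture}
\theoremstyle{remark}
\newtheorem*{Notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\Order}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Gm}{\mathbf{G}_{m}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Ns}{\mathcal{N}}
\newcommand{\ideal}[1]{\mathfrak{#1}}
\newcommand{\Frob}{\mathrm{Fr}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\sh}{\mathrm{sh}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}

\title[Finite presentation for punctured spectra]
	{Finite presentation of fundamental groups of punctured spectra}
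\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14B05; Secondary: 14F35, 14G45, 13A35}
\keywords{Local fundamental groups; finite presentation; wild ramification}

\begin{document}

\begin{abstract}
	A conjecture in SGA 2 predicts that local fundamental groups are topologically finitely generated
	and that their prime-to-$p$ quotients are topologically finitely presented.
	We show that for a complete normal local ring of dimension at least three
	with algebraically closed residue field,
	the whole group is topologically finitely presented,
	in both equal and mixed characteristic.
	For finite residue fields, this holds from dimension two on and without normality.
	The conjecture itself is obtained along the way.
	The main tools are Katz-Gabber extensions in families, test elements and tilting.
\end{abstract}

\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

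\section{Introduction}
\label{s:intro}

The starting point of this paper is a finiteness conjecture of Grothendieck:

\begin{Conj}[{\cite[Expos\'e XIII, Conjecture 3.1]{SGA2}}] \label{conj}
	Let $X$ be the punctured spectrum of a complete noetherian local ring $A$
	whose residue field $F$ is algebraically closed of characteristic exponent $p$.
	Suppose that $X$ is connected
	and that every irreducible component of $\Spec A$ has dimension $\ge 2$.
	Then:
	\begin{enumerate}
		\item $\pi_{1}(X)$ is topologically finitely generated.
		\item Its maximal pro-prime-to-$p$ quotient is topologically finitely presented.
	\end{enumerate}
\end{Conj}

Grothendieck-Murre \cite[Theorem 9.2]{GM71} settle (2) in dimension two.
The difficulty in (1) is wild ramification over the closed point.
In equal characteristic $p$, the finiteness of $H^{1}(X, \Z / p \Z)$
follows from Hartshorne-Speiser \cite{HS77},
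and Carvajal-Rojas-Schwede-Tucker \cite{CRST18} show that
$\pi_{1}(X)$ is finite if $A$ is strongly $F$-regular.
For general $A$, Suzuki \cite[Theorem 1.2]{Suz22} shows that
the maximal pro-nilpotent quotient of $\pi_{1}(X)$ is topologically finitely generated.

For proper varieties, more than finite generation is known:
the whole fundamental group is topologically finitely presented,
by Esnault-Shusterman-Srinivas \cite{ESS22} and Lara-Srinivas-Stix \cite{LSS24}.
(For tame fundamental groups of open varieties and rigid spaces, see \cite{ESS22} and \cite{AHLS26}.)
Our main result is a local counterpart, with no tameness condition:

\begin{Thm} \label{thm:main}
	In the situation of Conjecture \ref{conj},
	suppose that every irreducible component of $\Spec A$ has dimension $\ge 3$ and that
	\begin{itemize}
		\item[(C)] for each closed point $y \in X$,
			the punctured spectrum of the strict henselization $\Order_{X, y}^{\sh}$ is connected.
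	\end{itemize}
	Then $\pi_{1}(X)$ is topologically finitely presented.
\end{Thm}

The hypotheses hold for every normal or Cohen-Macaulay $A$ of dimension $\ge 3$.
Over a finite residue field, Grothendieck's hypotheses alone are enough:

\begin{Thm} \label{thm:finite}
	Let $A$ be a complete noetherian local ring with finite residue field
	whose punctured spectrum $X$ is connected and whose irreducible components have dimension $\ge 2$.
	Then $\pi_{1}(X)$ is topologically finitely presented.
\end{Thm}

Both proofs need finite generation as an input, so we prove it first.
Altogether we get:

\begin{Thm} \label{thm:conj}
	Both statements of Conjecture \ref{conj} hold.
\end{Thm}

For normal rings, larger closed subsets may be removed:

\begin{Thm} \label{thm:open}
	Let $A$ be a complete noetherian normal local ring of dimension $\ge 2$
	with algebraically closed residue field.
	Let $Z \subsetneq \Spec A$ be closed, with complement $U$.
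	\begin{enumerate}
		\item The quotient of $\pi_{1}(U)$ classifying covers
			that are tamely ramified at all height one primes of $A$
			is topologically finitely generated.
			In particular, so is $\pi_{1}(U)$ if $Z$ has codimension $\ge 2$.
		\item If $Z$ has codimension $\ge 3$, then $\pi_{1}(U)$ is topologically finitely presented.
	\end{enumerate}
\end{Thm}

We do not assert finite presentation of the whole group
for two-dimensional $A$ with algebraically closed residue field.
Our bound on $H^{2}$ has no analogue there:
$H^{2}(X, \Z / p \Z)$ is infinite already for $F[[x, y]]$ in characteristic $p$.

Here is the strategy.
As in \cite{ESS22}, we use Lubotzky's criterion,
which asks for a bound on $\dim H^{2}(\pi_{1}(X), M)$ linear in $\dim M$.
After a finite extension, $A$ is a completed local ring of a proper curve $C$ over a regular local base $S$,
and \emph{all} covers of $X$ extend to $C$ with only tame ramification along fixed sections.
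This comes from the Katz-Gabber theorem \cite{Kat86} and formal patching.
The combination is a known technique in the Harbater-Raynaud theory of covers of curves;
Sa\"idi applies it to formal germs of $p$-adic curves in \cite{Sai23} (see also \cite{Sai19}).
It gives finite generation,
and a Lefschetz argument that reduces finite presentation to dimension three.

In dimension three, the essential case is that of $p$-torsion $M$.
In equal characteristic, we use Frobenius actions on local cohomology as in \cite{HS77},
made uniform in $M$ by test elements.
In mixed characteristic, the fibration turns $H^{2}$
into unramified $H^{1}$ of $p$-torsion points of Jacobians over the two-dimensional base $S$.
We move all the ramification of these Galois modules into the locus $p = 0$, where Fontaine's bound applies.
We then tilt to characteristic $p$, exchange the roles of the two variables
and use the Katz-Gabber theorem a second time.

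Section \ref{s:prelim} collects standard facts and Section \ref{s:curve} constructs the curve.
Finite generation is proved in Section \ref{s:fg}.
Section \ref{s:red} reduces Theorems \ref{thm:main}, \ref{thm:conj} and \ref{thm:open} to normal rings of dimension three,
which occupy Sections \ref{s:three}--\ref{s:mixed}.
Theorem \ref{thm:finite} is proved in Section \ref{s:finite}.

\begin{Notation}
	Complete local rings are noetherian.
	We write $\ideal{m}$ for the maximal ideal of $A$ and $X = \Spec A \setminus \{\ideal{m}\}$.
	Unless stated otherwise, the residue field $F$ is algebraically closed of characteristic exponent $p$.
	A cover is a finite \'etale cover, and we drop the word ``topologically''.
	The absolute Galois group of a field $K$ is $G_{K}$,
	and $G_{K}^{\sigma}$ denotes ramification groups in the upper numbering.
	A module over a profinite group is a finite-dimensional continuous representation over a prime field $\F_{\ell}$.
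	We set $h^{i} = \dim H^{i}$.
	Constants in $O(\dim M)$ depend on neither $M$ nor $\ell$.
\end{Notation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Preliminaries}
\label{s:prelim}

Call a profinite group $\pi$ \emph{bounded} (resp.\ \emph{bounded away from $p$})
if $h^{2}(\pi, M) = O(\dim M)$ for all modules $M$ (resp.\ all those with $\ell \ne p$).
Besides purity of the branch locus and Abhyankar's lemma, we use the following facts.

\begin{itemize}
	\item[(P1)]
		A finitely generated profinite group is finitely presented if and only if it is bounded
		(\cite[Theorem 0.3]{Lub01}, in the form of \cite[Theorem 1.3]{ESS22}).
		Any finitely generated $\pi$ satisfies $h^{1}(\pi, M) = O(\dim M)$.
	\item[(P2)]
		For a connected noetherian scheme $T$, the map $H^{i}(\pi_{1}(T), M) \to H^{i}(T, M)$
		is bijective for $i \le 1$ and injective for $i = 2$.
	\item[(P3)]
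		In a complete local domain of dimension $n$,
		the zero set of at most $n - 2$ non-units stays connected when the closed point is removed
		(\cite[Expos\'e XIII, Th\'eor\`eme 2.1]{SGA2}).
	\item[(P4)]
		The tame fundamental group of a connected affine curve over an algebraically closed field
		is finitely generated and projective
		(\cite[Expos\'e XIII, Corollaire 2.12]{SGA1} and \cite[Theorem 1.2]{ESS22} for smooth curves;
		in general it is a free product of such groups and a free group, by descent along the normalization).
	\item[(P5)]
		Let $T' \to T$ be a finite surjection of noetherian schemes with $T$ connected.
		If the connected components of $T'$ have finitely generated $\pi_{1}$, then so has $T$.
		Suppose that they have finitely presented $\pi_{1}$,
		and that the $\pi_{1}$ of each component of $T' \times_{T} T'$ has finitely generated image
		in the product of the two groups to which it projects.
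		Then $\pi_{1}(T)$ is finitely presented.
		Both follow from the presentation in \cite[Expos\'e IX, Th\'eor\`eme 5.1]{SGA1}.
	\item[(P6)]
		The different of a finite Galois extension with group $G$
		of a complete discrete valuation field with perfect residue field
		has valuation $\int_{-1}^{\infty} (1 - |G^{\sigma}|^{-1}) d \sigma$, normalized for the base field.
\end{itemize}

\begin{Lem} \label{lem:descent}
	Let $\nu \colon T' \to T$ be a finite surjection of noetherian schemes
	and $T'' \subset T' \times_{T} T'$ a closed subscheme.
	Suppose that for every geometric point $\bar{y}$ of $T$,
	the graph with vertices $T'_{\bar{y}}$ and edges $T''_{\bar{y}}$ is connected.
	Then for $\F_{\ell}$-local systems $M$ on $T$,
	the kernel of $H^{2}(T, M) \to H^{2}(T', M)$ has dimension at most $h^{1}(T'', M) + O(\dim M)$.
\end{Lem}

\begin{proof}
	Write $\nu'' \colon T'' \to T$.
	The difference of the two pullbacks gives an exact sequence
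	$0 \to M \to \nu_{\ast} M \to \nu''_{\ast} M \to Q \to 0$.
	So the kernel has dimension at most $h^{1}(T'', M) + h^{0}(T, Q)$.
	Fix a finite partition of $T$ into connected strata
	on which $\nu_{\ast} \Z$ and $\nu''_{\ast} \Z$ are locally constant.
	On each stratum, $Q$ is locally constant of rank $O(\dim M)$.
	Hence $h^{0}(T, Q) = O(\dim M)$.
\end{proof}

Let $A$ be a complete normal local domain of dimension $d \ge 2$.
In equal characteristic, set $R = F[[t_{1}, \dots, t_{d - 1}]]$ and $\varpi = 1$.
In mixed characteristic, set $R = \ideal{o}[[t_{1}, \dots, t_{d - 2}]]$,
where $\ideal{o}$ is a discrete valuation ring finite over $W(F)$,
containing the $p$-th roots of unity, with uniformizer $\varpi$.
We call $A$ \emph{prepared} if we are given such an $R$,
a distinguished polynomial $g \in R[u]$ of positive degree
and a finite injection $R[[u]] \to A$ that is \'etale outside $V(g)$.

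\begin{Lem} \label{lem:prep}
	Let $Z \subsetneq \Spec A$ be closed.
	There is a prepared finite extension of $A$ in which the preimage of $Z$ lies in $V(\varpi g)$,
	and in $V(g)$ if $Z$ has codimension $\ge 2$.
\end{Lem}

\begin{proof}
	By the Cohen-Gabber theorem \cite[Expos\'e IV, Th\'eor\`emes 2.1.1 and 4.2.2]{ILO14},
	a normal finite extension of $A$ is finite over a ring $R[[u]]$,
	generically \'etale in equal characteristic and \'etale over the prime $(\varpi)$ in mixed characteristic.
	(Enlarging $\ideal{o}$ and normalizing a component preserves this.)
	Take a non-zero non-unit $h \in R[[u]]$, prime to $\varpi$, vanishing on the branch locus
	and on all irreducible components of the image of the preimage of $Z$ other than $V(\varpi)$.
	After a substitution $t_{i} \mapsto t_{i} + u^{n_{i}}$,
	Weierstrass preparation writes $h$ as a unit times a distinguished polynomial $g$.
\end{proof}

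%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Katz-Gabber extensions in families}
\label{s:curve}

Let $(R, \ideal{n})$ be any complete regular local ring with residue field $F$.
Set $P = R[[u]]$ and let $g \in R[u]$ be distinguished of positive degree.
Let $\mathcal{B}_{g}$ be the category of finite $P$-algebras that are \'etale over $P[1 / g]$.

\begin{Prop} \label{prop:patch}
	There is a contravariant functor $B \mapsto C(B)$
	from $\mathcal{B}_{g}$ to finite $\Proj^{1}_{R}$-schemes such that:
	\begin{enumerate}
		\item $C(B) \times_{\Proj^{1}_{R}} \Spec P = \Spec B$, functorially in $B$.
			In particular, $C(B)$ and $\Spec B$ have the same formal completion along $V(g)$.
		\item $C(B) \to \Proj^{1}_{R}$ is \'etale outside $V(g) \cup \infty$.
			Its completed local rings over the closed point of $\infty$
			have the form $R[[u^{-1 / m}]]$ with $m$ prime to $p$.
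		\item The functor commutes with base change along finite homomorphisms $R \to R'$ between such rings.
		\item If $B$ is a normal domain containing $P$, then $C(B)$ is normal and integral,
			has a section over $u = 1$, and has geometrically integral generic fiber.
	\end{enumerate}
\end{Prop}

\begin{proof}
	Write $R_{k}$ and $B_{k}$ for the reductions modulo $\ideal{n}^{k}$.
	As $g$ is distinguished, $B_{k}[1 / u]$ is \'etale over $R_{k}((u))$.
	By \cite[Theorem 1.4.1]{Kat86}, covers of $\Spec F((u))$ extend functorially
	to covers of $\Spec F[u^{\pm 1}]$ that are tame at $\infty$.
	Apply this to $B_{1}[1 / u]$.
	For some $n$ prime to $p$, the pullback of the result along $w^{n} = u^{-1}$
	extends to a $\mu_{n}$-equivariant cover of $\Spec F[w]$.
	This lifts uniquely to $R_{k}[w]$.
	Its $\mu_{n}$-invariants form a finite locally free $R_{k}[u^{-1}]$-algebra $E_{k}$, independent of $n$.
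	It is \'etale away from $\infty$,
	and its completion at $\infty$ is a product of rings $R_{k}[[u^{-1 / m}]]$ with $m \mid n$.

	The isomorphism $E_{1} \otimes F((u)) \cong B_{1}[1 / u]$ lifts uniquely to level $k$.
	Formal glueing of $E_{k}$ and $B_{k}$ (\cite[Tag 05ES]{Sta})
	gives coherent algebras on $\Proj^{1}_{R_{k}}$, compatible in $k$.
	Grothendieck's existence theorem now gives $C(B)$.
	Functoriality, (1), (3) and the form of the rings at $\infty$ follow from the construction;
	for the second sentence of (1), note that $R[u] / g^{k} = P / g^{k}$.
	The branch locus is closed and meets the closed fiber at most in $0$ and $\infty$.
	So each of its points specializes to one of these two, and hence lies in $V(g)$ or $\infty$.
	This proves (2).

	In (4), the completed local rings at closed points are $B$ or regular, so $C(B)$ is normal.
	Every component dominates $\Proj^{1}_{R}$ and there is one point over the origin, so $C(B)$ is connected.
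	Over $u = 1$ it is a cover of the strictly local scheme $\Spec R$ and thus has a section.
	An integral curve with a smooth rational point is geometrically integral.
\end{proof}

Now let $A$ be prepared.
Set $S = \Spec R$, $S^{\circ} = S \setminus \{\ideal{n}\}$ and $C = C(A)$.
Let $\eta \colon \Spec K \to S^{\circ}$ be the generic point,
$o \in C$ the point given by $\ideal{m}$, and $s$ a section over $u = 1$.
The reduced preimage $D \subset C$ of $\infty$ is a disjoint union of sections,
and $C \to S$ is smooth outside $V(g)$.
Put
	\[
		\U = C \setminus (D \cup \{o\}).
	\]
The geometric fibers of $\U$ over $S^{\circ}$ are affine curves,
and they are connected by Zariski's connectedness theorem.
A cover of a base change $\U_{T}$ is \emph{tame}
if \'etale locally along $D_{T}$ it is a disjoint union of Kummer covers of invertible degree.

Let $Y \to X$ be a cover, and write $Y = \Spec B \times_{A} X$ with $B$ finite over $A$.
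By (1) and (2), $C(B) \to C$ restricts to a tame cover of $\U$ with pullback $Y$.
If $B$ carries an action of a finite group $G$ making $Y$ a $G$-torsor, this cover is a $G$-torsor.
This applies also after a base change as in (3), since normality is not used.
Taking $B = \Gamma(Y, \Order_{Y})$ makes it functorial in $Y$.
Hence $\pi_{1}(X) \to \pi_{1}(\U)$ has a retraction
	\begin{equation} \label{eq:rho}
		\rho \colon \pi_{1}(\U) \to \pi_{1}(X)
	\end{equation}
that factors through the tame quotient.
We use $\rho$ to view $\pi_{1}(X)$-modules as local systems on $\U$.

For a finite group $G$ and $T$ \'etale over $S^{\circ}$,
let $\Hs_{G}(T)$ be the set of isomorphism classes of tame $G$-torsors on $\U_{T}$ trivialized along $s$.
These objects have no non-trivial automorphisms, so $\Hs_{G}$ is an \'etale sheaf.
For a geometric point $\bar{y}$ of $S^{\circ}$,
let $\Pi_{\bar{y}}$ be the tame fundamental group of $\U_{\bar{y}}$ based at $s(\bar{y})$.
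Write $\Pi$ for this group at the geometric generic point.

\begin{Prop} \label{prop:sheaf}
	The stalk of $\Hs_{G}$ at $\bar{y}$ is the finite set $\Hom(\Pi_{\bar{y}}, G)$.
	The formation of $\Hs_{G}$ commutes with restriction to closed subschemes of $S^{\circ}$.
	The map $\Hs_{G} \to \eta_{\ast} \eta^{\ast} \Hs_{G}$ is injective.
\end{Prop}

\begin{proof}
	Over an excellent strictly local base,
	tame covers of $C \setminus D$ are equivalent to tame covers of the closed fiber.
	This is the usual consequence of the unique infinitesimal lifting of \'etale and Kummer covers,
	Grothendieck's existence theorem and Artin approximation.
	With (P4), it gives the first two assertions.
	For $T$ \'etale over $S^{\circ}$, the scheme $\U_{T}$ is normal,
	so isomorphisms of torsors extend from its generic fiber.
	This gives the third.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

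\section{Finite generation}
\label{s:fg}

\begin{proof}[Proof of Theorem \ref{thm:open} (1)]
	Tameness is preserved by any extension of valued fields.
	So the group attached to a normal finite extension of $A$ maps to that of $A$, with open image.
	By Lemma \ref{lem:prep}, we may assume that $A$ is prepared and $Z \subset V(\varpi g)$.
	Let $C^{\circ}$ be the geometric generic fiber of $C \setminus (V(g) \cup D)$.
	By (P4), its tame fundamental group has a finite number $c$ of generators.
	It suffices to show that the group $G$ of any connected Galois cover of $U$
	that is tame at the height one primes is generated by $c + 1$ elements.

	In equal characteristic, set $R' = R$.
	In mixed characteristic, set $R' = R[\varpi^{1 / n}]$, where $n$ is the prime-to-$p$ part of $|G|$.
	The ring $A \otimes_{R} R'$ is a domain, since $A$ is unramified over $(\varpi)$.
	Let $A'$ be its normalization
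	and $B'$ the normalization of $A'$ in a component of the pullback of the cover.
	The group $H$ of $B' / A'$ is normal in $G$ with cyclic quotient.
	By Abhyankar's lemma and purity, $B'$ is \'etale over $R'[[u]][1 / g]$.
	By Proposition \ref{prop:patch},
	$C(B') \to C(A')$ induces a connected $H$-torsor over $C^{\circ}$.
	It is tame over $\infty$ by (2) of that proposition,
	and over $V(g)$ by (1) and the tameness of $B' / A'$.
	Hence $H$ is generated by $c$ elements.
\end{proof}

\begin{Prop} \label{prop:fg}
	Let $B$ be a local ring and $Z \subset \Spec B$ a closed subset
	that has codimension $\ge 2$ in each irreducible component.
	Every connected component of $\Spec B \setminus Z$ has finitely generated $\pi_{1}$ in the following cases:
	\begin{enumerate}
		\item $B$ is complete with algebraically closed residue field.
		\item $B$ is excellent, normal and strictly henselian.
	\end{enumerate}
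\end{Prop}

\begin{proof}
	Case (1) follows from Theorem \ref{thm:open} (1) and (P5), applied to the normalization.

	In case (2), the completion $\hat{B}$ is a domain,
	finite over a complete regular subring $P$ with the same residue field.
	Take a flat local map $P \to P_{1}$ to a complete local ring
	whose closed fiber is an algebraic closure of that field.
	Set $B_{1} = \hat{B} \otimes_{P} P_{1}$.
	It is local and torsion-free over $P_{1}$, so case (1) applies to $B_{1}$ and the preimage of $Z$.
	It remains to see that a connected cover $Y$ of $\Spec B \setminus Z$ stays connected over $B_{1}$.
	By flatness, the ring of functions of its pullback is $\Gamma(Y, \Order_{Y}) \otimes_{B} B_{1}$.
	This is local, because $\Gamma(Y, \Order_{Y})$ is a finite local $B$-algebra
	with purely inseparable residue extension.
\end{proof}

Case (1) contains Conjecture \ref{conj} (1).

\begin{Prop} \label{prop:ext}
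	Let $A \subset A'$ be a finite extension of complete normal local domains,
	$U \subset \Spec A$ an open subset with complement of codimension $\ge 2$, and $U'$ its preimage.
	If $\pi_{1}(U')$ is bounded (resp.\ bounded away from $p$), then so is $\pi_{1}(U)$.
\end{Prop}

\begin{proof}
	As $A$ is normal, $\Spec A' \to \Spec A$ is universally open.
	So all irreducible components of $\Spec (A' \otimes_{A} A')$ dominate $\Spec A$.
	By Proposition \ref{prop:fg}, $h^{1}(U' \times_{U} U', M) = O(\dim M)$.
	Now use Lemma \ref{lem:descent} and (P2).
\end{proof}

\begin{Prop} \label{prop:two}
	If $A$ is normal of dimension two, then $\pi_{1}(X)$ is bounded away from $p$.
\end{Prop}

\begin{proof}
	We may assume that $A$ is prepared.
	By \eqref{eq:rho} and (P2), it is enough to bound $h^{2}(\U, M)$.
	The scheme $\U$ is smooth over the trait $S$ along its closed fiber $\U_{F}$.
	So there is a Gysin sequence
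		\[
			H^{0}(\U_{F}, M(-1)) \to H^{2}(\U, M) \to H^{2}(\U_{K}, M).
		\]
	Both $K$ and the affine curve $\U_{\bar{K}}$ have $\ell$-cohomological dimension $\le 1$.
	Hence the last group is $H^{1}(K, H^{1}(\Pi, M))$.
	Since $G_{K}$ is procyclic modulo a pro-$p$ group,
	this has dimension at most $h^{1}(\Pi, M) = O(\dim M)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Reduction to dimension three}
\label{s:red}

The following will be proved in Sections \ref{s:three}--\ref{s:mixed}, independently of this section.

\begin{Prop} \label{prop:three}
	If $A$ is normal of dimension three, then $\pi_{1}(X)$ is bounded.
\end{Prop}

Here we deduce Theorems \ref{thm:main}, \ref{thm:conj} and \ref{thm:open} (2) from it.

\begin{Prop} \label{prop:nonnormal}
	Let $A$ be as in Conjecture \ref{conj}
	and let $X_{i}$ be the connected components of the normalization $T'$ of $X_{\mathrm{red}}$.
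	If all $\pi_{1}(X_{i})$ are bounded away from $p$, then so is $\pi_{1}(X)$.
	If they are all bounded and \textup{(C)} holds, then $\pi_{1}(X)$ is bounded.
\end{Prop}

\begin{proof}
	Write $T' \times_{X} T' = T_{0} \sqcup T_{1}$, where $T_{0}$ is the finite set of isolated points.
	Proposition \ref{prop:fg} gives $h^{1}(T_{1}, M) = O(\dim M)$.
	The residue fields of $T_{0}$ are complete discrete valuation fields with residue field $F$,
	so $h^{1}(T_{0}, M) = O(\dim M)$ for $\ell \ne p$.
	Lemma \ref{lem:descent} with $T'' = T_{0} \sqcup T_{1}$ gives the first assertion.

	For the second, we check that the lemma applies with $T'' = T_{1}$.
	Over a non-closed point of $X$, the graph is complete.
	Over a closed point $y$, its vertices index the connected components of $T' \times_{X} \Spec \Order_{X, y}^{\sh}$.
	Their images are closed subsets of positive dimension covering $\Spec \Order_{X, y}^{\sh}$.
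	If two images share a non-closed point, the two vertices are joined by an edge of $T_{1}$.
	So (C) makes the graph connected.
\end{proof}

The next statement says that purity fails at only finitely many points.
For schemes admitting a regular alteration, a closely related result is due to Stibitz \cite[Theorem 2]{Sti17}.

\begin{Prop} \label{prop:sigma}
	Let $A$ be prepared.
	There is a finite set $\Sigma \subset \Spec A$ such that
	the punctured spectrum of $A_{y}^{\sh}$ is simply connected for all $y \notin \Sigma$ of height $\ge 2$.
\end{Prop}

\begin{proof}
	Spreading out the normalization of a geometric fiber and using noetherian induction,
	we partition $S$ into finitely many regular irreducible locally closed subschemes $S_{j}$,
	each with the following data:
	\begin{itemize}
		\item a finite surjection $S_{j}' \to S_{j}$ that is radicial over a cover of $S_{j}$;
		\item a smooth $S_{j}'$-curve $\tilde{C}_{j}$ and a finite surjection $\tilde{C}_{j} \to C \times_{S} S_{j}'$.
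			It is radicial outside finitely many disjoint sections,
			whose preimage is set-theoretically a disjoint union of sections.
	\end{itemize}
	Let $\Sigma$ consist of the points of $V(g)$ over the generic points of the $S_{j}$.

	Let $y \notin \Sigma$ have height $n + 1 \ge 2$.
	If $y \notin V(g)$, then $A_{y}$ is regular and purity applies.
	Otherwise its image $\ideal{q} \in S$ has height $n$ and is a non-generic point of some $S_{j}$.
	Let $\hat{A}$ and $\hat{R}$ be the completions of $A_{y}^{\sh}$ and $R_{\ideal{q}}^{\sh}$.
	Since $S$ and $S_{j}$ are regular, there are $f_{1}, \dots, f_{n - 1} \in \hat{R}$
	such that $T = \Spec \hat{R} / (f)$ is a trait mapping into $S_{j}$.
	By Proposition \ref{prop:patch} (1), $\hat{A} / (f)$ is a completed local ring of $C_{T}$.
	Let $X_{0}$ be its punctured spectrum.

	Some trait $T'$, finite and radicial over $T$, lifts to $S_{j}'$.
	Pulling back $\tilde{C}_{j}$ gives a finite surjection $\bigsqcup_{a} \tilde{X}_{a} \to X_{0}$,
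	where the $\tilde{X}_{a}$ are punctured spectra of two-dimensional regular strictly local rings.
	They are simply connected.
	Either this surjection is radicial,
	or it is radicial outside one point $\xi$
	and each $\tilde{X}_{a}$ has exactly one geometric point over a geometric point at $\xi$.
	In the first case, covers of $X_{0}$ are trivial.
	In the second, a cover of $X_{0}$ has a section at $\xi$.
	This extends to each $\tilde{X}_{a}$, and the extensions descend to $X_{0}$.
	So $X_{0}$ is simply connected in both cases.

	A connected cover of the punctured spectrum of $A_{y}^{\sh}$ comes from a normal local domain,
	whose completion is again a domain.
	By (P3), the cover stays connected over $X_{0}$.
	So it has degree one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open} (2)]
	We may assume that $Z \ne \emptyset$, so $d = \dim A \ge 3$.
	By Lemma \ref{lem:prep}, Proposition \ref{prop:ext} and (P1),
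	we may assume that $A$ is prepared and $Z \subset V(g)$.
	Then $Z$ is finite over $S$, with image of dimension $\le d - 3$.
	By prime avoidance, choose part of a regular system of parameters $f_{1}, \dots, f_{d - 3}$ of $R$
	such that $S' = V(f)$ meets this image only in $\ideal{n}$.
	The punctured spectrum $X'$ of $A / (f)$ then lies in $U$.
	The ring $A / (f)$ is equidimensional of dimension three.
	By (P3), applied to $A$ and to the completions of $A_{y}^{\sh}$ for closed points $y \in X'$,
	the scheme $X'$ is connected and satisfies (C).
	So $\pi_{1}(X')$ is finitely presented by Propositions \ref{prop:three} and \ref{prop:nonnormal}.

	Let $U_{1}$ be obtained from $U$ by removing the closures of those points of $\Sigma$
	whose closure misses $X'$.
	Any closed set missing $X'$ has codimension $\ge 3$.
	The map $\pi_{1}(X') \to \pi_{1}(U_{1})$ is surjective by (P3).
	By Lemma \ref{lem:extend} below, every torsor on $X'$ under a finite group extends to a neighborhood of $X'$.
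	The branch locus of the normalization of $A$ in this extension misses $X'$,
	so its generic points lie in $\Sigma$ by Proposition \ref{prop:sigma}.
	Thus the torsor extends to $U_{1}$.
	It follows that $\pi_{1}(X') \cong \pi_{1}(U_{1})$.

	By Proposition \ref{prop:sigma} again, a cover of $U_{1}$ extends to $U$
	if and only if it is trivial on $U_{1} \times_{A} \Spec A_{y}^{\sh}$
	for all $y \in \Sigma \cap (U \setminus U_{1})$.
	These finitely many schemes have finitely generated $\pi_{1}$ by Proposition \ref{prop:fg} (2).
	So $\pi_{1}(U)$ is the quotient of $\pi_{1}(U_{1})$ by finitely many relations.
\end{proof}

\begin{Lem} \label{lem:extend}
	In the above situation, every torsor $Y' \to X'$ under a finite group $G$
	extends to an open neighborhood of $X'$ in $\Spec A$.
\end{Lem}

\begin{proof}
	By Zariski's main theorem, $Y'$ comes from a finite $A / (f)$-algebra with $G$-action.
	By Section \ref{s:curve}, it extends to a tame $G$-torsor on $\U_{S'}$.
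	Trivializing along $s$, we get a section $\phi$ of $\Hs_{G}$ over $S'^{\circ} = S' \cap S^{\circ}$.

	Let $q \colon \tilde{S} \to S^{\circ}$ be the normalization in a finite Galois extension, with group $\Gamma$,
	that splits the finite $G_{K}$-set $H = \eta^{\ast} \Hs_{G}$.
	Then $\eta_{\ast} H = (q_{\ast} H)^{\Gamma}$.
	By (P3), $q^{-1}(S'^{\circ})$ is connected.
	Hence the sections of $\eta_{\ast} H$ over $S^{\circ}$ and over $S'^{\circ}$ are both given by $H^{\Gamma}$.
	So $\phi$ extends to a section of $\eta_{\ast} H$ over $S^{\circ}$.
	The locus $S_{1} \subset S^{\circ}$ where this lies in the subsheaf $\Hs_{G}$
	is open and contains $S'^{\circ}$.
	We get a torsor on $\U_{S_{1}}$, and by pullback a torsor $Y$ on $U_{0} = \Spec A \times_{S} S_{1}$
	that agrees with $Y'$ on $X' \setminus V(\ideal{n} A)$.

	The closed set $S \setminus S_{1}$ meets $S'$ only in $\ideal{n}$, so it has codimension $\ge 2$.
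	The scheme $\Spec A[1 / g]$ is regular and flat over $S$.
	By purity, $Y$ extends to $U_{0} \cup \Spec A[1 / g]$, which contains $X'$.
	Finally $X'$ is regular of dimension two at the points of $V(\ideal{n} A)$,
	so the isomorphism with $Y'$ extends over $X'$.
\end{proof}

Theorem \ref{thm:main} follows from Theorem \ref{thm:open} (2), Proposition \ref{prop:nonnormal} and (P1).
For any $A$ as in Conjecture \ref{conj},
the same results and Proposition \ref{prop:two} show that $\pi = \pi_{1}(X)$ is bounded away from $p$.
Let $\pi'$ be its maximal pro-prime-to-$p$ quotient.
For $\ell \ne p$, the kernel of $\pi \to \pi'$ has no quotient of order $\ell$,
so $H^{2}(\pi', M)$ injects into $H^{2}(\pi, M)$.
For $\ell = p$, we have $H^{2}(\pi', M) = 0$.
Hence $\pi'$ is bounded, and Theorem \ref{thm:conj} follows.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Dimension three: unramified cohomology}
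\label{s:three}

We begin the proof of Proposition \ref{prop:three}.
Set $\pi = \pi_{1}(X)$.
By Proposition \ref{prop:ext}, we may assume that $A$ is prepared.
We may also assume that $C_{K}$ is smooth:
in characteristic $p$, replace $R$ by $R^{1 / p^{e}}$ for $e \gg 0$
and $A$ by the normalization of $A \otimes_{R} R^{1 / p^{e}}$.
Now $S^{\circ}$ is a Dedekind scheme.
Let $\Delta \subset S^{\circ}$ be a finite set of closed points
that contains the zeros of $\varpi$ and outside which $C$ is smooth.

For a $G_{K}$-module $N$, set $H^{1}_{\nr}(K, N) = H^{1}(S^{\circ}, \eta_{\ast} N)$.
This is the group of classes in $H^{1}(K, N)$ that vanish on the inertia groups of all height one primes.
The definition makes sense for any two-dimensional complete normal local domain.
For a finite separable extension $K' / K$ and a $G_{K'}$-module $N'$, we have
	\begin{equation} \label{eq:res}
		\begin{gathered}
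			h^{1}_{\nr}(K, N) \le h^{1}_{\nr}(K', N) + [K' : K] \dim N,
		\\
			h^{1}_{\nr}(K, \Ind N') = h^{1}_{\nr}(K', N').
		\end{gathered}
	\end{equation}
Indeed, the kernel of restriction is a quotient of $H^{0}(K, (\Ind N) / N)$, and finite pushforward is exact.

In this section, $M$ is a $\pi$-module over $\F_{\ell}$ with $\ell$ invertible in $K$.
(Thus $\ell = p$ is allowed in mixed characteristic.)
Let $N = Z^{1}(\Pi, M)$ be the space of cocycles.
It is a $G_{K}$-module through the section $s$, and $\dim N = O(\dim M)$ by (P4).
Let $N_{1}, N_{2}, \dots$ be its composition factors.

\begin{Prop} \label{prop:H2H1}
	We have $h^{2}(\pi, M) \le \sum_{i} h^{1}_{\nr}(K, N_{i}) + 2 |\Delta| \dim N$.
\end{Prop}

\begin{proof}
	Let $G$ be a finite quotient of $\pi$ through which the action on $M$ factors.
	Through $\rho$ and a fixed path to $s$, it defines a section $\phi$ of $\Hs_{G}$.
	Let $\Ns$ be the fiber of $\Hs_{M \rtimes G} \to \Hs_{G}$ over $\phi$,
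	that is, the abelian sheaf of tame $M$-torsors trivialized along $s$.
	By Proposition \ref{prop:sheaf}, it has stalks $Z^{1}(\Pi_{\bar{y}}, M)$ and injects into $\eta_{\ast} N$.

	A class $\alpha \in H^{2}(\pi, M)$ comes from an extension $\tilde{G}$ of $G$ by $M$, for $G$ large.
	The fiber of $\Hs_{\tilde{G}} \to \Hs_{G}$ over $\phi$ has non-empty stalks,
	since each $\Pi_{\bar{y}}$ is projective.
	So it is an $\Ns$-torsor.
	Baer sums go to sums of torsors, and we get a homomorphism
		\[
			H^{2}(\pi, M) \to H^{1}(S^{\circ}, \Ns).
		\]
	It is injective.
	Indeed, if the torsor is trivial, then $\pi_{1}(\U_{S^{\circ}}) \to G$ lifts to $\tilde{G}$.
	By purity $\pi_{1}(\U_{S^{\circ}}) = \pi_{1}(\U)$.
	Composing with $\pi \to \pi_{1}(\U)$ shows that $\alpha = 0$.

	At a point $y \notin \Delta$, the prime $\ell$ is invertible and the fiber is smooth.
	The Grothendieck-Ogg-Shafarevich formula gives
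	$\dim Z^{1}(\Pi_{\bar{y}}, M) = (1 - \chi(\U_{\bar{y}})) \dim M$, which equals $\dim N$.
	So $N$ is unramified outside $\Delta$, and $\eta_{\ast} N / \Ns$ is supported on $\Delta$.
	Hence $h^{1}(S^{\circ}, \Ns) \le h^{1}_{\nr}(K, N) + |\Delta| \dim N$.

	Let $0 \to N'' \to N' \to N_{i} \to 0$ be a step in a composition series of $N$.
	The cokernel of $\eta_{\ast} N' \to \eta_{\ast} N_{i}$ is supported on $\Delta$, so
	$h^{1}_{\nr}(K, N') \le h^{1}_{\nr}(K, N'') + h^{1}_{\nr}(K, N_{i}) + |\Delta| \dim N_{i}$.
	Summing over $i$ gives the result.
\end{proof}

\begin{Prop} \label{prop:jac}
	There is a finite separable extension $K' / K$, independent of $M$ and $\ell$, with the following property.
	Every non-trivial $N_{i}$ is a subquotient of $J[\ell]$ for an abelian variety $J$ over $K$
	that has semistable reduction over $K'$ at all height one primes.
\end{Prop}

\begin{proof}
	Let $G$ be as above, $\U' \to \U$ the associated $G$-torsor
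	and $C' \to C$ its extension from Proposition \ref{prop:patch}.
	Let $J$ be the Jacobian of $C'_{K}$.
	Since $M$ embeds in a sum of copies of $\F_{\ell}[G]$,
	each $N_{i}$ is a composition factor of $Z^{1}(\Pi, \F_{\ell}[G])$.
	The coboundaries form a trivial $G_{K}$-module, and the quotient is $H^{1}(\U'_{\bar{K}}, \F_{\ell})$.
	The points of $C'_{K} \setminus \U'_{K}$ and the $\ell$-th roots of unity are $K$-rational.
	So this quotient is an extension of a trivial module by $J[\ell]$.

	By \cite[Theorem 1.5 and Corollary 1.3]{Tem10},
	over the normalization of $S^{\circ}$ in some finite separable extension $K'$,
	the curve $C$ has a semistable modification $C^{\mathrm{ss}}$ that is an isomorphism near $D$.
	This choice does not involve $M$.
	The curve $C' \times_{C} C^{\mathrm{ss}}$ is \'etale over $C^{\mathrm{ss}}$ away from $D$
	and smooth over the base near $D$.
	So it is semistable, and so is $J$.
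\end{proof}

Trivial factors do not contribute to Proposition \ref{prop:H2H1}, since $S^{\circ}$ is simply connected.

\begin{Prop} \label{prop:away}
	The group $\pi$ is bounded away from $p$.
\end{Prop}

\begin{proof}
	Let $\ell \ne p$.
	Over $K'$, the inertia groups act unipotently on $N_{i}$, hence tamely.
	They act trivially outside $\Delta$.
	A cocycle representing a class in $H^{1}_{\nr}(K', N_{i})$
	therefore vanishes on all wild inertia groups and on all inertia groups outside $\Delta$.
	So it factors through the group of Theorem \ref{thm:open} (1)
	for the normalization of $R$ in $K'$ and the preimage of $\Delta \cup \{\ideal{n}\}$.
	That group is finitely generated and independent of $M$.
	By \eqref{eq:res}, $h^{1}_{\nr}(K, N_{i}) = O(\dim N_{i})$.
	Now apply Proposition \ref{prop:H2H1}.
\end{proof}

This settles Proposition \ref{prop:three} if $p = 1$.
From now on, $p$ is a prime and $\ell = p$.

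%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Equal characteristic case}
\label{s:equal}

Let $A$ have characteristic $p$.
For an $\F_{p}$-local system $M$ on $X$, let $\E = M \otimes \Order_{X}$ be the associated vector bundle,
with Frobenius endomorphism $\Frob$.
There is an exact sequence of \'etale sheaves
	\begin{equation} \label{eq:AS}
		0 \to M \to \E \xrightarrow{\Frob - 1} \E \to 0.
	\end{equation}

\begin{Lem} \label{lem:test}
	Let $A$ be normal of dimension $\ge 2$, with any perfect residue field.
	There is a regular sequence $x_{1}, x_{2} \in \ideal{m}$ with the following property.
	For any $M$ and $i$, an $\Frob$-stable subset of $H^{i}(X, \E)$ that is killed by a non-zero element of $A$
	is killed by $x_{1}$ and $x_{2}$.
\end{Lem}

\begin{proof}
	Let $c \ne 0$ be such that $A[1 / c]$ is regular.
	By \cite[Theorem 3.4 and its proof]{HH89}, $c$ has a power $x$ with this property:
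	for every $a \ne 0$, there are $e \ge 0$ and an $A$-linear map $\psi \colon \Frob^{e}_{\ast} A \to A$ with $\psi(a) = x$.
	Then multiplication by $x$ on $\Order_{X}$ is the additive map $\psi \circ a \circ \Frob^{e}$.
	Tensoring with $M$ gives $x \xi = \psi(a \Frob^{e} \xi)$ for $\xi \in H^{i}(X, \E)$.
	So $x$ kills any $\Frob$-stable subset killed by $a$.
	As $A$ is normal, there is a regular sequence in $\ideal{m}$ consisting of two such elements $c$.
\end{proof}

\begin{Prop}
	If $A$ is normal of dimension three, then $h^{2}(X, M) = O(\dim M)$.
\end{Prop}

\begin{proof}
	The bundle $\E$ has depth two at the closed points of $X$.
	So $H^{1}(X, \E)$ is finite-dimensional over $F$ by \cite[Expos\'e VIII, Corollaire 2.3]{SGA2},
	and $\Frob - 1$ is surjective on it.
	By \eqref{eq:AS}, $H^{2}(X, M) = H^{2}(X, \E)^{\Frob}$.
	By Lemma \ref{lem:test}, both this group and $H^{1}(X, \E)$ are killed by $x_{1}$ and $x_{2}$.

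	Extend $x_{1}, x_{2}$ to a system of parameters by an element $z$.
	There is a surjection $H^{1}(X, \E / x_{1}) \to H^{2}(X, \E)[x_{1}]$ whose kernel is a quotient of $H^{1}(X, \E)$.
	So the preimage of $H^{2}(X, \E)[x_{1}, x_{2}]$ is killed by $x_{2}^{2}$,
	and thus lies in the image of $H^{0}(X, \E / (x_{1}, x_{2}^{2}))$.
	The latter is an $F((z))$-vector space of dimension $c \dim M$, where
		\[
			c = \dim_{F((z))} A[1 / z] / (x_{1}, x_{2}^{2}).
		\]
	Hence every finitely generated $F[[z]]$-submodule of $H^{2}(X, \E)[x_{1}, x_{2}]$
	is generated by $c \dim M$ elements.

	Let $Q$ be the $F[[z]]$-submodule generated by finitely many elements of $H^{2}(X, \E)^{\Frob}$.
	It is $\Frob$-stable and of finite length, so $\Frob$ is nilpotent on $z Q$.
	Thus $Q^{\Frob}$ injects into $(Q / z Q)^{\Frob}$,
	whose $\F_{p}$-dimension is at most $\dim_{F} Q / z Q \le c \dim M$.
\end{proof}

With Proposition \ref{prop:away} and (P2), this proves Proposition \ref{prop:three} in equal characteristic.

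%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Mixed characteristic case: tilting}
\label{s:mixed}

Let $R'$ be a two-dimensional complete normal local domain of mixed characteristic
with residue field $F$ and fraction field $K'$.
Call a $G_{K'}$-module over $\F_{p}$ \emph{flat}
if it extends to a finite flat group scheme over the local ring of every height one prime of $R'$.
Subquotients of flat modules are flat, by schematic closure.

\begin{Prop} \label{prop:flat}
	For flat modules $N$, we have $h^{1}_{\nr}(K', N) = O(\dim N)$.
\end{Prop}

This implies Proposition \ref{prop:three}, as follows.
Replace the field $K'$ of Proposition \ref{prop:jac} by a fixed finite extension
in which all ramification indices over $\Delta$ are divisible by $p$.
At a prime over $\Delta$ where $J$ has toric rank $\tau$,
the monodromy pairing is now divisible by $p$.
So the component group of the N\'eron model has $p$-torsion of order $p^{\tau}$
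(\cite[Expos\'e IX, Sections 10 and 11]{SGA7}).
The $p$-torsion of the N\'eron model is then quasi-finite, flat and separated of constant rank, hence finite.
At the other height one primes, $J$ has good reduction.
So the $N_{i}$ are flat over $K'$.
Propositions \ref{prop:H2H1} and \ref{prop:flat} and \eqref{eq:res} now give $h^{2}(\pi, M) = O(\dim M)$ for $\ell = p$.

To prove Proposition \ref{prop:flat}, we need three lemmas.
In the first two, $k$ is any perfect field of characteristic $p$, $W = W(k)$ and $R_{0} = W[[v]]$.
The first removes ramification in characteristic zero.
Its Artin-Schreier-type equation is a familiar device in $p$-adic Hodge theory.
Finite \'etale maps to polydiscs followed by tilting also appear, for affinoids, in Achinger's work \cite{Ach17}.

\begin{Lem} \label{lem:belyi}
	Let $R' \supset R_{0}$ be a finite extension with $R'$ a normal domain.
	There are a normal domain $R''$, finite over $R_{0}$ and \'etale over $R_{0}[1 / p]$,
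	and a finite injective $W$-algebra map $R' \to R''$ (not $R_{0}$-linear in general).
\end{Lem}

\begin{proof}
	We may assume that $R'$ is generically Galois over $R_{0}$, say of degree $m$.
	It is \'etale over $R_{0}[1 / p \delta]$ for a separable polynomial $\delta \in W[v]$.
	Write $a \delta + b \delta' = p^{e}$ with $a, b \in W[v]$.
	Set $\varepsilon = m p^{e}$ and $\Phi(v, y) = \delta(v) - y^{m}$.
	Then
		\begin{equation} \label{eq:jac}
			\varepsilon = m a \Phi + m b \Phi_{v} - a y \Phi_{y}.
		\end{equation}
	Choose $n$ with $p^{n} \in p \varepsilon^{2} W$.
	Let $R_{1}$ be the normalization of $R_{0}[y_{0}]$, where $y_{0}$ is a root of
		\[
			y^{m p^{n + 1}} + p^{n} y = \delta(v).
		\]
	The derivative of this equation at $y_{0}$ is $p^{n}$ times a unit.
	So $R_{1}$ is \'etale over $R_{0}[1 / p]$.
	For $z = y_{0}^{p^{n + 1}}$, we have $\Phi(v, z) = p^{n} y_{0}$.
	By \eqref{eq:jac}, $\varepsilon = \alpha \Phi_{v}(v, z) + \beta \Phi_{y}(v, z)$ for some $\alpha, \beta \in R_{1}$.
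	Hence
		\[
			\Phi(v + \varepsilon \alpha T, z + \varepsilon \beta T) = \varepsilon^{2} (p c + T + T^{2} Q(T))
		\]
	with $c \in R_{1}$ and $Q \in R_{1}[T]$.
	By Hensel's lemma, this has a root $T \in p R_{1}$.
	We obtain $w \in v + p R_{1}$ such that $\delta(w)$ is an $m$-th power in $R_{1}$.

	Define $\theta \colon R_{0} \to R_{1}$ by $v \mapsto w$.
	It is finite since $(p, w) = (p, v)$, and hence injective.
	Its ramification indices over the zeros of $\delta$ in $\Spec R_{0}[1 / p]$ are divisible by $m$.
	Let $R''$ be the normalization of an irreducible component of $R' \otimes_{R_{0}, \theta} R_{1}$.
	By Abhyankar's lemma, $R''$ is \'etale over $R_{1}[1 / p]$.
	We make it an $R_{0}$-algebra through the original inclusion $R_{0} \subset R_{1}$.
\end{proof}

Put $v_{n} = (1 + v)^{1 / p^{n}} - 1$, and let $\kappa$ be the perfection of $k((v))$.
The completion of $\bigcup_{n} W[[v_{n}]]_{(p)}$ is $W(\kappa)$.
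Let $L$ be its fraction field, and set $\Lambda = \Z_{p} \rtimes \Z_{p}^{\times}$.

\begin{Lem} \label{lem:tilt}
	There is an exact sequence
		\[
			1 \to \pi_{1}(k[[t, v]][1 / t]) \to \pi_{1}(R_{0}[1 / p]) \to \Lambda \to 1,
		\]
	whose first map is compatible with the field of norms isomorphism
	$G_{\kappa((t))} \cong G_{L(\mu_{p^{\infty}})} \subset G_{L}$.
	In particular, the decomposition and inertia groups over $(t)$
	are the intersections of those over $(p)$ with the first group.
\end{Lem}

\begin{proof}
	Let $R_{\infty} = \bigcup_{n} W[\zeta_{p^{n}}][[v_{n}]]$.
	Then $R_{\infty}[1 / p]$ is a connected pro-\'etale $\Lambda$-torsor over $R_{0}[1 / p]$.
	Let $R_{\infty}^{\flat}$ be the perfection of $k[[t, v]]$.
	The rules $\zeta_{p^{n}} - 1 \mapsto t^{1 / p^{n}}$ and $v_{n} \mapsto v^{1 / p^{n}}$
	identify $R_{\infty} / (\zeta_{p} - 1)$ with $R_{\infty}^{\flat} / (t^{1 / p})$.
	So the $p$-adic completion of $R_{\infty}$ is perfectoid,
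	and its tilt is the $t$-adic completion of $R_{\infty}^{\flat}$.
	Covers of the generic fibers are unchanged by these completions (\cite[Proposition 5.4.53]{GR03}),
	by tilting (\cite[Theorem 7.12]{Sch12}) and by perfection.
	This gives the sequence.

	The fraction field of $R_{\infty}$ has a unique valuation over $(p)$,
	and it has the same completion as $L(\mu_{p^{\infty}})$.
	The tilt of this completion is the completed perfection of the field of norms $\kappa((t))$
	(\cite[Section 4]{Win83}).
	The induced map from $k[[t, v]]$ is the natural one, as one checks modulo $t^{1 / p}$.
	The compatibility is then the functoriality of tilting.
\end{proof}

The third lemma is an Euler-Poincar\'e bound in the spirit of Pink \cite{Pin00}.
It uses $F[[v]]$ as the base and $t$ as the coordinate on the curve,
which is possible only after tilting.

\begin{Lem} \label{lem:charp}
	Take $k = F$ and $\sigma > 0$.
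	Let $N$ be an $\F_{p}$-local system on $\Spec F[[t, v]][1 / t]$
	on which $G_{\kappa((t))}^{\sigma}$ acts trivially.
	Then the classes in $H^{1}(F[[t, v]][1 / t], N)$ that vanish on inertia over $(t)$
	form a space of dimension at most $(\sigma + 2) \dim N$.
\end{Lem}

\begin{proof}
	Apply Proposition \ref{prop:patch} with $R = F[[v]]$ and $u = g = t$.
	As in \eqref{eq:rho}, we get a homomorphism
	$\pi_{1}(\Gm \otimes \bar{\kappa}) \to \pi_{1}(F[[t, v]][1 / t])$.
	It is surjective by (4), kills wild inertia at $\infty$ by (2),
	and restricts to the natural map on $G_{\bar{\kappa}((t))}$ by (1).
	So our classes inject into $H^{1}(\Gm \otimes \bar{\kappa}, N)$.
	They vanish on inertia at $0$ by assumption, and at $\infty$ because tame inertia has order prime to $p$.
	Thus they lie in $H^{1}(\Proj^{1}_{\bar{\kappa}}, j_{\ast} N)$, where $j$ is the inclusion of $\Gm$.

	Let $G$ be the monodromy group of $N$
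	and $q \colon Y \to \Proj^{1}_{\bar{\kappa}}$ the corresponding map of smooth proper curves.
	Set $\E = (q_{\ast} \Order_{Y} \otimes N)^{G}$.
	The map $\Frob - 1$ on $\E$ is surjective for the \'etale topology, with kernel $j_{\ast} N$.
	It is also surjective on $H^{0}(\E)$.
	Hence $h^{1}(j_{\ast} N) \le \dim_{\bar{\kappa}} H^{1}(\E)$.
	Since $q^{\ast} \E$ embeds in the trivial bundle $\Order_{Y} \otimes N$,
	we have $\E \cong \bigoplus \Order(- a_{i})$ with $a_{i} \ge 0$.
	So $\dim H^{1}(\E) \le - \deg \E$.

	Let $\ideal{D}$ be the different of $q$.
	Locally on $\Proj^{1}$, take a basis $b_{i}$ of $q_{\ast} \Order_{Y}$
	with trace-dual basis $b_{i}^{\ast} \in \ideal{D}^{-1}$.
	Every section $\xi$ of $\Order_{Y} \otimes N$ equals $\sum_{i} b_{i}^{\ast} \sum_{\gamma \in G} \gamma(b_{i} \xi)$.
	So $\ideal{D}$ kills $(\Order_{Y} \otimes N) / q^{\ast} \E$, and
		\[
			- \deg \E \le \frac{\deg \ideal{D}}{|G|} \dim N.
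		\]
	By (P6), the points $0$ and $\infty$ contribute at most $\sigma + 1$ and $1$ to $\deg \ideal{D} / |G|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
	Take $k = F$.
	By Lemma \ref{lem:belyi} and \eqref{eq:res},
	we may assume that $R'$ is finite over $R_{0}$ and \'etale over $R_{0}[1 / p]$.
	A flat module $N$ is a local system on $\Spec R'[1 / p]$.
	So $N_{0} = \Ind N$ is a local system on $\Spec R_{0}[1 / p]$ of rank $O(\dim N)$.
	By \eqref{eq:res}, we have to bound the space of classes in $H^{1}(R_{0}[1 / p], N_{0})$
	that vanish on inertia over $(p)$.

	Let $L' / L$ be a finite extension that splits $R' \otimes_{R_{0}} L$.
	Over $L'$, the module $N_{0}$ is a direct sum of pullbacks of $N$.
	So it comes from a finite flat group scheme killed by $p$ over the integers of $L'$,
	whose residue field is perfect.
	By Fontaine's theorem \cite[Th\'eor\`eme A]{Fon85},
	$G_{L'}^{\sigma}$ acts trivially for $\sigma \ge p e / (p - 1)$,
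	where $e$ is the absolute ramification index of $L'$.
	Ramification filtrations are compatible, up to Herbrand functions,
	with the fixed extension $L' / L$ and with the field of norms (\cite[Corollaire 3.3.6]{Win83}).
	Hence $G_{\kappa((t))}^{\sigma}$ acts trivially on $N_{0}$ for some $\sigma$ independent of $N$.

	As $\Lambda$ is finitely generated,
	the restriction map $H^{1}(R_{0}[1 / p], N_{0}) \to H^{1}(F[[t, v]][1 / t], N_{0})$ given by Lemma \ref{lem:tilt}
	has kernel of dimension $O(\dim N)$.
	It sends our classes into the space bounded in Lemma \ref{lem:charp}.
\end{proof}

This completes the proofs of Proposition \ref{prop:three}
and of Theorems \ref{thm:main}, \ref{thm:conj} and \ref{thm:open}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Finite residue fields}
\label{s:finite}

Now let the residue field $k$ of $A$ be finite.
First suppose that $A$ is normal of dimension $\ge 2$.
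Let $\bar{X}$ be the punctured spectrum of the completion of $A^{\sh}$.
This completion does not change covers of the punctured spectrum (\cite[Expos\'e XX, Section 2.1]{ILO14}).
So $\pi_{1}(X)$ is an extension of $\hat{\Z}$ by $\pi_{1}(\bar{X})$.
It is therefore finitely generated, and finitely presented if $\dim A \ge 3$.
If $\dim A = 2$, it is bounded away from $p$,
by Proposition \ref{prop:two} and the Hochschild-Serre spectral sequence.
By (P5), finite generation holds for every $A$ as in Theorem \ref{thm:finite}.
Hence the proof of Proposition \ref{prop:ext} applies to punctured spectra in the present setting.

\begin{Prop} \label{prop:finite2}
	If $A$ is normal of dimension two, then $\pi_{1}(X)$ is finitely presented.
\end{Prop}

\begin{proof}
	Suppose that $A$ has characteristic $p$.
	Take $x_{1}, x_{2}$ as in Lemma \ref{lem:test}.
	For any vector bundle $\E$ on $X$, the module $\Gamma(\E) = \Gamma(X, \E)$ is maximal Cohen-Macaulay.
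	So the \v{C}ech classes $n / x_{1}^{a} x_{2}^{b}$ identify $\Gamma(\E) / (x_{1}^{a}, x_{2}^{b})$
	with $H^{1}(X, \E)[x_{1}^{a}, x_{2}^{b}]$.
	For fixed $a$ and $b$, the $\F_{p}$-dimension of this group is proportional to the rank of $\E$.

	Let $M$ be a module over $\F_{p}$ and $\alpha \in H^{2}(\pi_{1}(X), M)$.
	Inducing from an open subgroup that kills $\alpha$,
	we get an exact sequence of modules $0 \to M \to M' \to M'' \to 0$
	and a class $\beta \in H^{1}(X, M'')$ with boundary $\alpha$.
	Let $\E, \E', \E''$ be the associated bundles.
	The module
		\begin{equation} \label{eq:coker}
			\operatorname{Coker}(\Gamma(\E') \to \Gamma(\E''))
			= \operatorname{Ker}(H^{1}(X, \E) \to H^{1}(X, \E'))
		\end{equation}
	is $\Frob$-stable of finite length, so it is killed by $x_{1}$ and $x_{2}$.
	So is the image of $\beta$ in $H^{1}(X, \E'')$, which is therefore of the form $n'' / x_{1} x_{2}$.
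	Lift $x_{1} n''$ to $n' \in \Gamma(\E')$.
	By \eqref{eq:AS}, $H^{2}(X, M)$ is the cokernel of $\Frob - 1$ on $H^{1}(X, \E)$.
	Computing the boundary with \v{C}ech cochains,
	we find that $\alpha$ is represented by a class $\xi \in H^{1}(X, \E)$
	whose image in $H^{1}(X, \E')$ is $\pm (\Frob - 1)(n' / x_{1}^{2} x_{2})$.
	By \eqref{eq:coker}, $\xi$ is killed by $x_{1}^{2 p + 1}$ and $x_{2}^{p + 1}$.
	Hence $h^{2}(\pi_{1}(X), M) = O(\dim M)$, and $\pi_{1}(X)$ is bounded.

	Suppose that $A$ has mixed characteristic.
	By Lemma \ref{lem:belyi}, we may assume that $A$ is finite over $R_{0}$ and \'etale over $R_{0}[1 / p]$.
	Let $\Gamma = \pi_{1}(A[1 / p])$ and let $H$ be the kernel of $\Gamma \to \Lambda$.
	By Lemma \ref{lem:tilt}, $H = \pi_{1}(A^{\flat}[1 / t])$
	for a normal domain $A^{\flat}$ finite over $k[[t, v]]$.
	Let $H_{0}$ be the closed subgroup generated by the groups $I \cap H$,
	where $I$ runs over the inertia groups of $\Gamma$ above $p$.
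	It is normal in $\Gamma$, and $H / H_{0} = \pi_{1}(X^{\flat})$,
	where $X^{\flat}$ is the punctured spectrum of $A^{\flat}$.
	This group is finitely presented by the first case.
	Closed subgroups of $\Lambda$ are finitely presented, so $\Gamma / H_{0}$ is too.
	The group $\pi_{1}(X)$ is its quotient by the images of the groups $I$.
	These form finitely many conjugacy classes,
	and each embeds in $\Lambda$ and so is finitely generated.
\end{proof}

\begin{Prop} \label{prop:bddram}
	Let $A$ be normal of dimension $\ge 2$
	and $\Spec E \to X$ a finite morphism, with $E$ a local field.
	Then $G_{E} \to \pi_{1}(X)$ kills $G_{E}^{\sigma}$ for some $\sigma$ if $E$ has characteristic $p$.
\end{Prop}

\begin{proof}
	The assertion is insensitive to finite extensions of $E$.
	So we may replace $A$ by a normal finite extension of a two-dimensional quotient domain
	through which the morphism factors,
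	and take $E$ to be the residue field of a closed point of $X$.
	In mixed characteristic, arrange the situation of the previous proof.
	By Lemma \ref{lem:tilt}, an open subgroup of $G_{E}$ maps to $\pi_{1}(X)$ through $\pi_{1}(X^{\flat})$,
	as the Galois group of a closed point of $X^{\flat}$
	whose residue field is, up to perfection, a finite extension of $E$.
	So we may assume that $A$ has characteristic $p$.

	Let $q \colon Y \to X$ be a Galois cover and $E' / E$ the resulting residue extension.
	Apply \eqref{eq:coker} to the trace map $q_{\ast} \F_{p} \to \F_{p}$.
	We find that $x_{1}$ and $x_{2}$ are traces of elements of $\Gamma(Y, \Order_{Y})$.
	So the trace of $\Order_{E'}$ contains the ideal $(x_{1}, x_{2}) \Order_{E}$,
	whose valuation $c$ is finite and independent of $Y$.
	Hence the different of $E' / E$ has valuation $< c + 1$.
	By (P6), $G_{E}^{2 c + 1}$ acts trivially on $E'$.
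\end{proof}

Finally let $A$ be as in Theorem \ref{thm:finite}, and let $T'$ be the normalization of $X_{\mathrm{red}}$.
We have shown that the components of $T'$ have finitely presented $\pi_{1}$,
and that the positive-dimensional components of $T' \times_{X} T'$ have finitely generated $\pi_{1}$.
The other components are points whose residue fields $E$ are local fields.
If $E$ has characteristic zero, then $G_{E}$ is finitely generated (\cite[Theorem 7.4.1]{NSW08}).
If it has characteristic $p$,
then by Proposition \ref{prop:bddram} both projections factor through some $G_{E} / G_{E}^{\sigma}$.
By Deligne \cite{Del84}, this is a quotient of the absolute Galois group of a $p$-adic field,
so it is finitely generated as well.
Now (P5) proves Theorem \ref{thm:finite}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
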